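\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}

\title[Sparse vectors and moment polytopes]
{Sparse vectors and moment polytopes of unit tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14L24, 14N07, 53D20, 68Q17}


\keywords{Moment polytopes, Border rank, Kronecker coefficients}

\begin{abstract}
We show that the moment polytope of a representation of a connected reductive group is covered by the moment polytopes of sums of weight vectors with affinely independent weights.
We deduce that the Kronecker polytope of format $n\times n\times n$ lies in the moment polytope of the unit tensor of size $3n-2$.
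Hence the moment polytope approach to border rank, proposed by B\"urgisser and Ikenmeyer, cannot give superlinear lower bounds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group and $V$ be a finite dimensional representation of $G$. Every irreducible closed $G$-stable cone $X\subset V$ has a moment polytope $\Delta(X)$. It records, up to scaling, which irreducible representations occur in the coordinate ring of $X$ (\cite{Ness,Brion}). For a nonzero vector $v$, denote by $\Delta(v)$ the polytope of the cone generated by the orbit of $v$. An inclusion of cones gives an inclusion of polytopes, so polytopes can be used to show that one vector is not a degeneration of another.

Let $V=\C^n\otimes\C^n\otimes\C^n$ and $G=GL_n\times GL_n\times GL_n$. In this case $\Delta(V)$ is the Kronecker polytope $\Delta_{(n,n,n)}$. A tensor $w$ has border rank at most $r$ if and only if it is a degeneration of the unit tensor
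$$\langle r\rangle=\sum_{a=1}^{r}\varepsilon_a\otimes\varepsilon_a\otimes\varepsilon_a.$$
A general tensor has border rank about $n^2/3$. It is a central problem of algebraic complexity theory to prove a lower bound which is superlinear in $n$ for an explicit tensor, in particular for the matrix multiplication tensor.

In \cite{BI11}, B\"urgisser and Ikenmeyer developed geometric complexity theory for this problem. They proposed to compare moment polytopes: if $\Delta(w)\not\subset\Delta(\langle r\rangle)$, then the border rank of $w$ exceeds $r$. They also obtained the first results on the polytopes of unit tensors and of matrix multiplication tensors. In \cite{BCLNWZ}, van den Berg, Christandl, Lysikov, Nieuwboer, Walter and Zuiddam proved that the polytope of matrix multiplication is smaller than the Kronecker polytope, so polytopes do distinguish these two families.

The power of this approach is measured by the least $r$ such that $\Delta(\langle r\rangle)$ contains $\Delta_{(n,n,n)}$. This number lies between $n$ and the border rank of a general tensor. To our knowledge, its order of growth was not known, and it was open whether moment polytopes can give superlinear lower bounds.

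Limitations are known for some other methods. Efremenko, Garg, Oliveira and Wigderson (\cite{EGOW}) proved that methods based on ranks of matrices give only linear lower bounds for tensors of order three. For the comparison of the padded permanent with the determinant, B\"urgisser, H\"uttenhain and Ikenmeyer (\cite{BHI}) excluded obstructions coming from saturated monoids, and B\"urgisser, Ikenmeyer and Panova (\cite{BIP}) excluded all occurrence obstructions. These results do not cover the moment polytopes of tensors.

Return to an arbitrary pair $(G,V)$. Fix any basis $e_1,\dots,e_N$ of $V$ consisting of weight vectors, and let $e_J=\sum_{j\in J}e_j$. Our main result (Theorem \ref{thm:main} and Corollary \ref{cor:cover}) gives
$$\Delta(V)=\bigcup_{J}\Delta(e_J),$$
where $J$ runs over the nonempty subsets whose weights are affinely independent. Such a subset has at most $\operatorname{rank}G+1$ elements, however large $V$ is.

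In Section \ref{sec:secant}, we apply this to tensors of any order and any format. For order three we obtain
$$\Delta_{(n,n,n)}\subset\Delta(\langle 3n-2\rangle).$$
This answers the above question in the negative. The best lower bound that moment polytopes give for a tensor is within a factor $3$ of its largest flattening rank (Theorem \ref{thm:barrier}). In particular, they cannot show that the exponent of matrix multiplication is greater than $2$, and passing to Kronecker powers does not help. We also find that every solvable instance of the one-body quantum marginal problem has a solution of small border rank.

Two finer questions are not decided here. We do not determine whether $3n-2$ can be replaced by $n$. We also do not exclude occurrence obstructions which disappear after the highest weight is multiplied by a positive integer.

The proof fixes the coordinates of a vector one at a time, along a flag of subspaces stable under a Borel subgroup. This scheme comes from the orbit algorithms of Belitskii (see \cite{Sergeichuk}) and of B\"urgstein and Hesselink (\cite{BH}). The closest earlier result is due to Lapid (\cite{Lapid}). For a connected solvable group, his greedy procedure either finds a point of an open orbit whose support has linearly independent weights, or stops at a coordinate which is an invariant function. In our situation there is usually no open orbit, and such coordinates do occur. We use the projectivity of a geometric invariant theory quotient to show that each of them can be set to zero.

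For representations of quivers, the supports with linearly independent weights are the forests. Thus our theorem is an analogue, for arbitrary representations and moment polytopes, of the results of Ringel (\cite{Ringel}) and Weist (\cite{Weist}) on tree modules. The number $3n-2$ appears in \cite{BI13} as the limit of one particular way of proving that highest weight vectors vanish, which uses the chromatic index. Our result shows that the same number limits every argument based on the inclusion of moment polytopes.

\section{Moment polytopes and border rank}

\subsection{Moment polytopes}\label{sub:polytopes}

All varieties are reduced and defined over $\C$. They need not be irreducible, and they carry the Zariski topology.

Let $G$ be a connected reductive group and $B=T\ltimes U$ be a Borel subgroup, with maximal torus $T$ and unipotent radical $U$. We identify the characters of $B$ with those of $T$. Dominant weights and highest weights are taken with respect to the Borel subgroup opposite to $B$. Denote by $L_\lambda$ the irreducible representation of highest weight $\lambda$. Then $L_\lambda^*$ has a unique $B$-stable line, and this line has weight $-\lambda$.

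Let $V$ be a nonzero finite dimensional representation of $G$, and $\C[V]_m$ be the space of homogeneous polynomials of degree $m$ on $V$. For a character $\lambda$ of $T$, define
$$\C[V]_m^{\lambda}=\{f\in\C[V]_m\,\,|\,\,f(bv)=\lambda(b)f(v)\textrm{ for all $b\in B$, $v\in V$}\}.$$
This space is zero unless $\lambda$ is dominant. For dominant $\lambda$, evaluation at a nonzero vector of the $B$-stable line gives an isomorphism
\begin{equation}\label{eq:hom}
\operatorname{Hom}_G(L_\lambda^*,\C[V]_m)\cong\C[V]_m^{\lambda}.
\end{equation}

By a $G$-cone we mean a nonzero irreducible closed subvariety $X\subset V$ which is stable under $G$ and under scalar multiplication. Define
$$S(X)=\{(\lambda,m)\,\,|\,\,\textrm{some $f\in\C[V]_m^\lambda$ does not vanish identically on $X$}\}.$$
By complete reducibility, $(\lambda,m)\in S(X)$ if and only if $L_\lambda^*$ occurs in $\C[X]_m$. The moment polytope $\Delta(X)$ is the real convex hull of the points $\lambda/m$, where $(\lambda,m)\in S(X)$ and $m>0$.

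\begin{theorem}[\cite{Brion}]\label{thm:brion}
The set $S(X)$ is a finitely generated monoid. The set $\Delta(X)$ is a polytope with rational vertices, and its rational points are exactly the points $\lambda/m$ with $(\lambda,m)\in S(X)$ and $m>0$.
\end{theorem}

It is clear that $X\subset X'$ implies $\Delta(X)\subset\Delta(X')$. For $0\neq v\in V$, let $X_v$ be the closure of $\C^*Gv$, and let $\Delta(v)=\Delta(X_v)$.

\subsection{Border rank}\label{sub:rank}

Let $k\geq2$ and $\bn=(n_1,\dots,n_k)$ be a tuple of positive integers. Let
$$V_{\bn}=\C^{n_1}\otimes\cdots\otimes\C^{n_k},\qquad G_{\bn}=GL_{n_1}\times\cdots\times GL_{n_k}.$$
We take for $B$ the lower triangular matrices and for $T$ the diagonal matrices. The standard basis vectors of each factor are denoted by $\varepsilon_1,\varepsilon_2,\dots$.

The weights which occur in $S(V_\bn)$ in degree $m$ are tuples $\lambda=(\lambda^{(1)},\dots,\lambda^{(k)})$ of partitions of $m$, where $\lambda^{(i)}$ has at most $n_i$ parts. By Schur--Weyl duality, for any such tuple the dimension of $\C[V_\bn]_m^\lambda$ is the Kronecker coefficient
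$$g(\lambda)=\dim\bigl([\lambda^{(1)}]\otimes\cdots\otimes[\lambda^{(k)}]\bigr)^{\mathfrak{S}_m},$$
where $[\lambda^{(i)}]$ is the Specht module (\cite{Landsberg}). This number does not depend on $\bn$. The polytope $\Delta_\bn=\Delta(V_\bn)$ is the Kronecker polytope.

Let $\sigma_r(V_\bn)$ be the closure of the set of sums of $r$ decomposable tensors. It is a $G_\bn$-cone. The border rank $\underline{R}(w)$ of $0\neq w\in V_\bn$ is the least $r$ such that $w\in\sigma_r(V_\bn)$. The unit tensor of size $r$ is
$$\langle r\rangle=\sum_{a=1}^r\varepsilon_a\otimes\cdots\otimes\varepsilon_a.$$
If $n_i\geq r$ for all $i$, then $X_{\langle r\rangle}=\sigma_r(V_\bn)$.

Weights and polytopes of different formats are compared by appending zeros. The following lemma is well known, and we include the short proof.

\begin{lemma}\label{lem:format}
Let $n_i\leq n_i'$ for all $i$, and regard $V_\bn$ as a subspace of $V_{\bn'}$.
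\begin{enumerate}
\item[(1)] For $0\neq w\in V_\bn$, the polytope $\Delta(w)$ is the same for $G_\bn$ and for $G_{\bn'}$.
\item[(2)] For any $r\geq1$, we have $\Delta(\sigma_r(V_\bn))\subset\Delta(\langle r\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf{Proof}]
Let $p:V_{\bn'}\rightarrow V_\bn$ be the coordinate projection. Lower triangular matrices preserve the kernel of $p$, and they act on the quotient through their upper left blocks. If each $\lambda^{(i)}$ has at most $n_i$ parts, then $f\mapsto f\circ p$ is therefore an injection
$$\C[V_\bn]_m^\lambda\rightarrow\C[V_{\bn'}]_m^\lambda.$$
It is bijective, since both spaces have dimension $g(\lambda)$.

Suppose instead that some $\lambda^{(i)}$ has more than $n_i$ parts. Then the corresponding Schur functor vanishes on spaces of dimension $n_i$. Hence $\C[V_{\bn'}]_m^\lambda$ restricts to zero on every subspace $W_1\otimes\cdots\otimes W_k$ with $\dim W_j=n_j$ for all $j$, and so it vanishes on $G_{\bn'}w$. Now (1) follows from the inclusions
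$$G_\bn w\subset p(G_{\bn'}w)\subset\overline{G_\bn w}.$$

For (2), take $n'_i=\max(n_i,r)$. If $f$ is nonzero on $\sigma_r(V_\bn)$, then $f\circ p$ is nonzero on $\sigma_r(V_{\bn'})=X_{\langle r\rangle}$.
\end{proof}

For a nonzero tensor $w$, define
$$P(w)=\min\{r\geq 1\,\,|\,\,\Delta(w)\subset\Delta(\langle r\rangle)\}.$$
Lemma \ref{lem:format} gives $P(w)\leq\underline{R}(w)$. The number $P(w)$ is the best lower bound for $\underline{R}(w)$ which can be obtained by comparing moment polytopes as proposed in \cite{BI11}.

\section{Sparse vectors}\label{sec:sparse}

\subsection{A covering of the moment polytope}\label{sub:cover}

Let $G$ and $V$ be as in Section \ref{sub:polytopes}. Fix a basis $e_1,\dots,e_N$ of $V$ consisting of weight vectors, and let $\chi_j$ be the weight of $e_j$. Denote by $x_1,\dots,x_N$ the dual coordinates. For $J\subset\{1,\dots,N\}$, let
$$e_J=\sum_{j\in J}e_j.$$
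Let $\mathcal{J}$ be the set of all nonempty $J$ such that the family $(\chi_j)_{j\in J}$ is affinely independent.

\begin{theorem}\label{thm:main}
Let $(\lambda,m)\in S(V)$ with $m>0$. There exist $J\in\mathcal{J}$, an integer $s\geq1$ and $f\in\C[V]_{sm}^{s\lambda}$ such that $f(e_J)\neq0$.
\end{theorem}

We postpone the proof to Section \ref{sub:proof}, and first draw two consequences.

\begin{corollary}\label{cor:cover}
We have $\Delta(V)=\bigcup_{J\in\mathcal{J}}\Delta(e_J)$.
\end{corollary}

\begin{proof}[\bf{Proof}]
The right hand side is a finite union of polytopes contained in $\Delta(V)$. By Theorem \ref{thm:brion} and Theorem \ref{thm:main}, it contains all rational points of $\Delta(V)$. These points are dense in $\Delta(V)$.
\end{proof}

A $B$-invariant polynomial is $G$-invariant. So the case $\lambda=0$ of Theorem \ref{thm:main} is a statement about semistable vectors.

\begin{corollary}\label{cor:semistable}
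If $\C[V]^G\neq\C$, then some homogeneous invariant of positive degree is nonzero at a vector $e_J$ with $J\in\mathcal{J}$.
\end{corollary}\qed

The size of $J$ in Theorem \ref{thm:main} cannot be reduced in general. Indeed, if $f(e_J)\neq0$, then $f$ contains a monomial in the variables $x_j$ with $j\in J$. Hence $\lambda/m$ lies in the convex hull of $\{\chi_j\,|\,j\in J\}$. For a general rational point of $\Delta(V)$, this forces $|J|\geq\dim\Delta(V)+1$.

\subsection{A closedness property}\label{sub:closed}

Let $H$ be a linear algebraic group acting on a variety $\Omega$. Let $H$ act on $\Omega\times\C$ through the first factor. We say that the pair $(H,\Omega)$ has Property \textbf{C} if every closed $H$-stable subset of $\Omega\times\C$ has closed image under the projection to $\C$.

The graph of an invariant regular function is closed and $H$-stable. This gives the first lemma.

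\begin{lemma}\label{lem:function}
If $(H,\Omega)$ has Property \textbf{C}, then every $H$-invariant regular function $\Omega\rightarrow\C$ has closed image.
\end{lemma}\qed

The next two lemmas allow us to shrink the group and the variety.

\begin{lemma}\label{lem:subgroup}
Let $H'\subset H$ be a closed subgroup such that $H/H'$ is complete. If $(H,\Omega)$ has Property \textbf{C}, then so does $(H',\Omega)$.
\end{lemma}

\begin{proof}[\bf{Proof}]
Let $Z\subset\Omega\times\C$ be closed and $H'$-stable. The set
$$\{(hH',z)\in H/H'\times(\Omega\times\C)\,\,|\,\,h^{-1}z\in Z\}$$
is well defined and closed. Since $H/H'$ is complete, its image $HZ$ in $\Omega\times\C$ is closed. The sets $Z$ and $HZ$ have the same image in $\C$, and the image of $HZ$ is closed by assumption.
\end{proof}

Lemma \ref{lem:subgroup} applies to Borel subgroups and to subgroups of finite index.

\begin{lemma}\label{lem:fibre}
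Let $\varphi:\Omega\rightarrow Y$ be an equivariant morphism of $H$-varieties. Let $y\in Y$ be a point such that $\varphi^{-1}(Hy)$ is closed in $\Omega$, and let $H_y$ be its stabilizer. If $(H,\Omega)$ has Property \textbf{C}, then so does $(H_y,\varphi^{-1}(y))$.
\end{lemma}

\begin{proof}[\bf{Proof}]
Let $Z\subset\varphi^{-1}(y)\times\C$ be closed and $H_y$-stable. Consider the action map
$$a:H\times\varphi^{-1}(y)\times\C\rightarrow\varphi^{-1}(Hy)\times\C.$$
It is a base change of the orbit map $H\rightarrow Hy$, which is smooth and surjective. Hence $a$ is open and surjective.

An element of $H$ which maps one point of $\varphi^{-1}(y)$ to another lies in $H_y$. Since $Z$ is $H_y$-stable, it follows that $a^{-1}(HZ)=H\times Z$. This set is closed. Therefore $HZ$ is closed in $\varphi^{-1}(Hy)\times\C$, and hence in $\Omega\times\C$. Again, $Z$ and $HZ$ have the same image in $\C$.
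\end{proof}

We now construct the pair to which these lemmas will be applied. Let
$$\tilde G=G\times\C^*,\qquad\tilde B=B\times\C^*,\qquad\tilde T=T\times\C^*,$$
where $\C^*$ acts on $V$ by scalars. For $(\lambda,m)\in S(V)$ with $m>0$, define
$$\Omega_{\lambda,m}=\{v\in V\,\,|\,\,f(v)\neq0\textrm{ for some $s\geq1$ and some $f\in\C[V]_{sm}^{s\lambda}$}\}.$$
This is a nonempty open $\tilde B$-stable subset of $V$, and it does not contain $0$.

\begin{proposition}\label{prop:closed}
The pair $(\tilde B,\Omega_{\lambda,m})$ has Property \textbf{C}.
\end{proposition}

\begin{proof}[\bf{Proof}]
We use Mumford's shifting trick (see the appendix to \cite{Ness}).

\textbf{(1)} Let $y\in\mathbb{P}(L_\lambda^*)$ be the $B$-stable line, and let $F=Gy$. This is a projective variety. By the Borel--Weil theorem, $H^0(F,\mathcal{O}(s))\cong L_{s\lambda}$ for all $s\geq 1$. The line bundle $\mathcal{L}=\mathcal{O}(m)\boxtimes\mathcal{O}(1)$ on $\mathbb{P}(V)\times F$ is ample and $G$-linearized. By (\ref{eq:hom}), we have
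$$H^0(\mathbb{P}(V)\times F,\mathcal{L}^{\otimes s})^G\cong(\C[V]_{sm}\otimes L_{s\lambda})^G\cong\C[V]_{sm}^{s\lambda}.$$
The composite isomorphism is the restriction of sections to $\mathbb{P}(V)\times\{y\}$, after a trivialization of $\mathcal{O}(1)$ at $y$. Let $W\subset\mathbb{P}(V)\times F$ be the semistable locus for $\mathcal{L}$. Then for $v\neq0$,
\begin{equation}\label{eq:fibre}
([v],y)\in W\iff v\in\Omega_{\lambda,m}.
\end{equation}

\textbf{(2)} By geometric invariant theory (Chapter 1 of \cite{MFK}), there is a good quotient $W\rightarrow M$, and $M$ is projective. The morphism $W\times\C\rightarrow M\times\C$ is also a good quotient, so it maps closed $G$-stable subsets to closed subsets. The projection $M\times\C\rightarrow\C$ is closed, because $M$ is projective. Hence $(G,W)$ has Property \textbf{C}.

\textbf{(3)} Let $\tilde W$ be the preimage of $W$ in $(V\setminus\{0\})\times F$. It is a principal $\C^*$-bundle over $W$. So the closed $\tilde G$-stable subsets of $\tilde W\times\C$ are the preimages of the closed $G$-stable subsets of $W\times\C$. Thus $(\tilde G,\tilde W)$ has Property \textbf{C}. By Lemma \ref{lem:subgroup}, so does $(\tilde B,\tilde W)$.

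Apply Lemma \ref{lem:fibre} to the projection $\tilde W\rightarrow F$ and to the point $y$, which is fixed by $\tilde B$. By (\ref{eq:fibre}), the fibre over $y$ is $\Omega_{\lambda,m}$. The proposition follows.
\end{proof}

\subsection{Triangular actions}\label{sub:triangular}

Let $H=D\ltimes R$, where $D$ is a torus and $R$ is a unipotent group. Let $\psi_1,\dots,\psi_N$ be characters of $D$. An action of $H$ on $\C^N$ is called triangular, with characters $\psi_1,\dots,\psi_N$, if the coordinates $x_1,\dots,x_N$ satisfy the following conditions:
\begin{enumerate}
\item[(a)] $x_j(tv)=\psi_j(t)x_j(v)$ for all $t\in D$ and $v\in\C^N$;
\item[(b)] for each $u\in R$, the difference $x_j(uv)-x_j(v)$ is a polynomial in $x_1(v),\dots,x_{j-1}(v)$.
\end{enumerate}
The polynomials in (b) may have constant terms, so $R$ need not fix the origin. This generality is needed for the induction. As before, $e_J$ is the point with $x_j=1$ for $j\in J$ and $x_j=0$ for $j\notin J$.

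\begin{proposition}\label{prop:triangular}
Let $H$ act triangularly on $\C^N$ with characters $\psi_1,\dots,\psi_N$. Let $\Omega\subset\C^N$ be a nonempty open $H$-stable subset such that $(H,\Omega)$ has Property \textbf{C}. Then there is a subset $J\subset\{1,\dots,N\}$, possibly empty, such that $(\psi_j)_{j\in J}$ is linearly independent and $e_J\in\Omega$.
\end{proposition}

\begin{proof}[\bf{Proof}]
We use induction on $N$, for all groups $H$ simultaneously. For $N=0$, take $J=\emptyset$.

Let $N\geq1$. By (b), there is a homomorphism of algebraic groups $c:R\rightarrow(\C,+)$ such that $x_1(uv)=x_1(v)+c(u)$. It is either zero or surjective. The action of $H$ descends to the line $\C$ through $x_1$. On this line $t\in D$ acts as multiplication by $\psi_1(t)$, and $u\in R$ acts as translation by $c(u)$.

For $z\in\C$, let $E_z$ be the hyperplane $x_1=z$. We identify it with $\C^{N-1}$ by means of $x_2,\dots,x_N$. The set $\Omega\cap E_z$ is open in $E_z$.

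\textbf{(1)} Assume that $\Omega\cap E_0\neq\emptyset$. The $H$-orbit of $0\in\C$ is $\{0\}$ if $c=0$, and it is $\C$ otherwise. In both cases it is closed. The stabilizer of $0$ is $H'=D\ltimes\ker c$. By Lemma \ref{lem:fibre} applied to $x_1:\Omega\rightarrow\C$, the pair $(H',\Omega\cap E_0)$ has Property \textbf{C}.

The action of $H'$ on $E_0$ is triangular with characters $\psi_2,\dots,\psi_N$. The induction hypothesis gives a subset $J\subset\{2,\dots,N\}$ with the required properties.

\textbf{(2)} Assume that $\Omega\cap E_0=\emptyset$. The image $x_1(\Omega)$ is dense in $\C$, it is $H$-stable, and it does not contain $0$. In particular $c$ is not surjective, so $c=0$.

If $\psi_1$ were trivial, then $x_1$ would be $H$-invariant. By Lemma \ref{lem:function}, $x_1(\Omega)$ would be closed, and hence equal to $\C$. This is impossible, so $\psi_1$ is nontrivial.

It follows that the orbit of $1\in\C$ is $\C\setminus\{0\}$, and that this orbit equals $x_1(\Omega)$. Thus $\Omega\cap E_1\neq\emptyset$, and the preimage of the orbit in $\Omega$ is all of $\Omega$. The stabilizer of $1$ is $(\ker\psi_1)\ltimes R$. Let $D'$ be the identity component of $\ker\psi_1$, and let $H'=D'\ltimes R$. By Lemma \ref{lem:fibre} and Lemma \ref{lem:subgroup}, the pair $(H',\Omega\cap E_1)$ has Property \textbf{C}.

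Substituting $x_1=1$ in (b), we see that the action of $H'$ on $E_1$ is triangular, with characters $\psi_2|_{D'},\dots,\psi_N|_{D'}$. By the induction hypothesis, there is a subset $J'\subset\{2,\dots,N\}$ such that $(\psi_j|_{D'})_{j\in J'}$ is linearly independent and $e_J\in\Omega$, where $J=\{1\}\cup J'$.

Finally, suppose that $\sum_{j\in J}a_j\psi_j=0$ with $a_j\in\mathbb{Z}$. Restriction to $D'$ gives $a_j=0$ for all $j\in J'$. Since $\psi_1$ is a nontrivial character of a torus, $a_1=0$ as well. Hence $(\psi_j)_{j\in J}$ is linearly independent.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}\label{sub:proof}

\begin{proof}[\bf{Proof of Theorem \ref{thm:main}}]
Choose a cocharacter $\gamma$ of $T$ which is positive on all roots of $U$. Renumber the basis so that
$$\langle\chi_1,\gamma\rangle\leq\langle\chi_2,\gamma\rangle\leq\cdots\leq\langle\chi_N,\gamma\rangle.$$
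For $u\in U$, the vector $ue_j-e_j$ is then a linear combination of the $e_l$ with $l>j$. Hence the action of $\tilde B=\tilde T\ltimes U$ on $V$ is triangular, with characters $\psi_j=(\chi_j,1)$.

By Proposition \ref{prop:closed}, we can apply Proposition \ref{prop:triangular} to $\Omega_{\lambda,m}$. We obtain a subset $J$ such that $e_J\in\Omega_{\lambda,m}$ and the characters $(\chi_j,1)$ with $j\in J$ are linearly independent. The last condition says that $(\chi_j)_{j\in J}$ is affinely independent. Since $0\notin\Omega_{\lambda,m}$, the set $J$ is nonempty, so $J\in\mathcal{J}$. The definition of $\Omega_{\lambda,m}$ now provides $s$ and $f$.
\end{proof}

\section{Moment polytopes of secant varieties}\label{sec:secant}

\subsection{Kronecker polytopes and unit tensors}\label{sub:unit}

We use the notation of Section \ref{sub:rank}. Define
$$r(\bn)=1+\sum_{i=1}^k(n_i-1).$$
For $\bn=(n,n,n)$, we have $r(\bn)=3n-2$.

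\begin{theorem}\label{thm:secant}
Let $r\geq r(\bn)$.
\begin{enumerate}
\item[(1)] We have $\Delta_\bn=\Delta(\sigma_r(V_\bn))\subset\Delta(\langle r\rangle)$.
\item[(2)] We have $\Delta(w)=\Delta_\bn$ for all $w$ in a dense open subset of $\sigma_r(V_\bn)$.
\item[(3)] There is an integer $M\geq1$, depending only on $\bn$, such that $(M\lambda,Mm)\in S(\sigma_r(V_\bn))$ for all $(\lambda,m)\in S(V_\bn)$.
\end{enumerate}
\end{theorem}

\begin{proof}[\bf{Proof}]
Take the weight basis of $V_\bn$ formed by the tensors $\varepsilon_{a_1}\otimes\cdots\otimes\varepsilon_{a_k}$. Their weights lie in the affine subspace of $\mathbb{R}^{n_1}\times\cdots\times\mathbb{R}^{n_k}$ where the coordinates of each block have sum $1$. This subspace has dimension $r(\bn)-1$. Hence $|J|\leq r(\bn)$ for all $J\in\mathcal{J}$. Each basis vector is decomposable, so
\begin{equation}\label{eq:sparse}
e_J\in\sigma_{r(\bn)}(V_\bn)\subset\sigma_r(V_\bn)\qquad\textrm{for all $J\in\mathcal{J}$}.
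\end{equation}

\textbf{(1)} Corollary \ref{cor:cover} and (\ref{eq:sparse}) give $\Delta_\bn\subset\Delta(\sigma_r(V_\bn))$. The opposite inclusion is clear. The inclusion in $\Delta(\langle r\rangle)$ is Lemma \ref{lem:format}(2).

\textbf{(2)} By (1) and Theorem \ref{thm:brion}, each vertex of $\Delta_\bn$ has the form $\lambda/m$, where some $f\in\C[V_\bn]_m^\lambda$ is nonzero on $\sigma_r(V_\bn)$. Choose one such polynomial for each vertex. Since $\sigma_r(V_\bn)$ is irreducible, these polynomials are simultaneously nonzero on a dense open subset of it. For $w$ in this subset, the convex set $\Delta(w)$ contains all vertices of $\Delta_\bn$.

\textbf{(3)} The monoid $S(V_\bn)$ has finitely many generators, and they can be taken of positive degree. By Theorem \ref{thm:main} and (\ref{eq:sparse}), each generator lies in the monoid $S(\sigma_{r(\bn)}(V_\bn))$ after multiplication by some positive integer. Let $M$ be a common multiple of these integers.
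\end{proof}

The equality in Theorem \ref{thm:secant}(1) remains true if the polytopes are formed for any connected reductive subgroup $G'$ of $G_\bn$. Indeed, after conjugation a maximal torus of $G'$ is diagonal. The same decomposable tensors then form a weight basis for $G'$. Their weights are restrictions of the previous ones, so (\ref{eq:sparse}) still holds.

\subsection{The lower bounds given by moment polytopes}\label{sub:barrier}

For $w\in V_\bn$, let $\rho_i(w)$ be the rank of the $i$-th flattening
$$(\C^{n_i})^*\rightarrow\bigotimes_{j\neq i}\C^{n_j}$$
of $w$. The inequality $\underline{R}(w)\geq\max_i\rho_i(w)$ is the most elementary lower bound for border rank. The next theorem shows that moment polytopes improve it by a factor of less than $k$.

\begin{theorem}\label{thm:barrier}
For every nonzero tensor $w$ of order $k$, we have
$$\max_{1\leq i\leq k}\rho_i(w)\leq P(w)\leq1+\sum_{i=1}^k(\rho_i(w)-1).$$
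\end{theorem}

\begin{proof}[\bf{Proof}]
Let $\rho=(\rho_1(w),\dots,\rho_k(w))$. After a change of bases, $w$ lies in $V_\rho$. By Lemma \ref{lem:format}(1), we may assume that $\bn=\rho$. Theorem \ref{thm:secant}(1) gives
$$\Delta(w)\subset\Delta_\bn\subset\Delta(\langle r(\bn)\rangle),$$
which proves the upper bound.

For the lower bound, fix $i$. The $n_i\times n_i$ minors of the $i$-th flattening span a $G_\bn$-submodule of $\C[V_\bn]_{n_i}$, on which $GL_{n_i}$ acts by $\det^{-1}$. One of these minors is nonzero at $w$. Hence there exists $(\lambda,n_i)\in S(X_w)$ such that $\lambda^{(i)}=(1,\dots,1)$ has $n_i$ parts. On the other hand, a point of $\Delta(\langle r\rangle)$ has at most $r$ nonzero coordinates in each block. So $\Delta(w)\subset\Delta(\langle r\rangle)$ implies $r\geq n_i$.
\end{proof}

Let $\mathrm{MM}_q$ be the tensor of multiplication of $q\times q$ matrices. It has order three, and its three flattening ranks are equal to $q^2$. For any tensor $w$ of order $k$, let $w^{\boxtimes s}$ be its $s$-th Kronecker power. This is again a tensor of order $k$, and $\rho_i(w^{\boxtimes s})=\rho_i(w)^s$. Theorem \ref{thm:barrier} gives the following formulas.

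\begin{corollary}\label{cor:mm}
For every $q\geq1$,
$$q^2\leq P(\mathrm{MM}_q)\leq3q^2-2.$$
For every nonzero tensor $w$,
$$\lim_{s\rightarrow\infty}P(w^{\boxtimes s})^{1/s}=\max_i\rho_i(w).$$
\end{corollary}\qed

By the first formula, comparing moment polytopes gives no lower bound greater than $2$ for the exponent of matrix multiplication. By the second formula, it gives no lower bound beyond $\max_i\rho_i(w)$ for the asymptotic rank of any tensor $w$.

\subsection{Quantum marginals}\label{sub:marginals}

Give $V_\bn$ its standard Hermitian form. A unit vector $w\in V_\bn$ has $k$ one-body marginals. The $i$-th one is the partial trace of $ww^*$ over all factors except the $i$-th. Let $\operatorname{sp}(w)$ be the tuple of their spectra, each listed in decreasing order.

We also consider the representation $\bigwedge^p\C^d$ of $GL_d$, where $1\leq p\leq d$. For a unit vector $w$ in this space, let $\operatorname{sp}(w)$ be the decreasingly ordered spectrum of its one-body marginal, normalized to have trace $p$. The possible values of $\operatorname{sp}(w)$ are described by the generalized Pauli constraints (\cite{AK}). Let $\sigma_r(\bigwedge^p\C^d)$ be the closure of the set of sums of $r$ decomposable vectors $v_1\wedge\cdots\wedge v_p$.

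\begin{theorem}[\cite{Ness,Brion}; see also \cite{WDGC}]\label{thm:spectra}
Let $X$ be a $G_\bn$-cone in $V_\bn$, or a $GL_d$-cone in $\bigwedge^p\C^d$. Then
$$\Delta(X)=\{\operatorname{sp}(w)\,\,|\,\,w\in X,\ \|w\|=1\}.$$
\end{theorem}

Together with Corollary \ref{cor:cover}, this shows that states of small border rank already have all possible one-body spectra.

\begin{corollary}\label{cor:marginals}
The following statements hold.
\begin{enumerate}
\item[(1)] For every unit vector $w\in V_\bn$, there is a unit vector $w'\in V_\bn$ of border rank at most $r(\bn)$ which has the same one-body marginals as $w$.
\item[(2)] For every unit vector $w\in\bigwedge^p\C^d$, there is a unit vector $w'\in\sigma_d(\bigwedge^p\C^d)$ which has the same one-body marginal as $w$.
\end{enumerate}
\end{corollary}

\begin{proof}[\bf{Proof}]
\textbf{(1)} By Theorem \ref{thm:secant}(1) and Theorem \ref{thm:spectra}, there is a unit vector $w'\in\sigma_{r(\bn)}(V_\bn)$ with $\operatorname{sp}(w')=\operatorname{sp}(w)$. After applying a suitable unitary transformation to each factor, the marginals themselves agree.

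\textbf{(2)} The vectors $\varepsilon_{a_1}\wedge\cdots\wedge\varepsilon_{a_p}$ with $a_1<\cdots<a_p$ are decomposable and form a weight basis. Their weights lie in an affine hyperplane of $\mathbb{R}^d$, so $|J|\leq d$ for all $J\in\mathcal{J}$. By Corollary \ref{cor:cover}, the cone $\sigma_d(\bigwedge^p\C^d)$ has the same moment polytope as $\bigwedge^p\C^d$. The rest of the argument is the same as in (1).
\end{proof}

\end{document}
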